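\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}\newcommand{\cO}{\mathcal O}\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}\newcommand{\one}{\mathbf 1}\newcommand{\fJ}{\mathfrak J}
\newcommand{\wt}{\widetilde}\newcommand{\wh}{\widehat}\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\disc}{disc}
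\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\wgt}{wt}

\begin{document}
\title{The third term in the counting functions of quartic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Shankar and Tsimerman showed that the smoothed count of $S_4$-quartic fields with finitely many local conditions has main terms of sizes $X$ and $X^{5/6}$, with an error of $O(X^{13/16+o(1)})$. We prove that their error term is asymptotic to an explicit positive multiple of $X^{3/4}\log X$, and we expand the count unconditionally up to $O(X^{19/26+\eps})$. The new term comes from a double pole at $s=3/4$ of the Shintani zeta functions of pairs of ternary quadratic forms, whose leading coefficient we compute.
\end{abstract}

\section{Introduction}

Bhargava \cite{B2} found the asymptotic number of $S_4$-quartic fields of bounded discriminant, and Belabas--Bhargava--Pomerance \cite{BBP} obtained a power saving. For smoothed counts, Shankar and Tsimerman \cite{ST1,ST2} found a second main term. In this article we determine the true size of their error term.

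We first fix notation. For each place $v$ of $\Q$, let $\Sigma_v$ be a nonempty set of \'etale quartic $\Q_v$-algebras, containing all of them for almost every $v$. Write $F(\Sigma)$ for the set of $S_4$-quartic fields $K$ with $K_v\in\Sigma_v$ for all $v$. Given a smooth compactly supported $\psi:\R_{\geq0}\to\R$, with Mellin transform $\wt\psi$, put
\[
N_\Sigma(\psi,X):=\sum_{K\in F(\Sigma)}\psi\Bigl(\frac{|\Delta(K)|}{X}\Bigr).
\]
The main result of \cite{ST2} gives explicit constants $C_1(\Sigma)$ and $C_{5/6}(\Sigma)$ such that
\begin{equation}\label{eq:ST}
N_\Sigma(\psi,X)=C_1(\Sigma)\wt\psi(1)X+C_{5/6}(\Sigma)\wt\psi(5/6)X^{5/6}+O(X^{13/16+o(1)}).
\end{equation}
For an \'etale quartic $\Q_p$-algebra $K$, let $\ind_K(\xi)=\det(1,\xi,\xi^2,\xi^3)$ be the index form on $\cO_K/\Z_p$, and give $\cO_K/\Z_p$ volume $1$. Set $(\kappa_0,\kappa_1,\kappa_2)=(3,\sqrt2,1)$ and
\begin{multline*}
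C_{3/4}(\Sigma):=\frac{\Gamma(1/4)^4\zeta(1/2)^2}{96\pi}\Bigl(\sum_{K=\R^{4-2i}\times\C^i\in\Sigma_\infty}\frac{\kappa_i}{\#\Aut(K)}\Bigr)\\
\times\prod_p\Bigl(1-\frac1{p^{1/2}}\Bigr)^2\Bigl(1-\frac1p\Bigr)\sum_{K\in\Sigma_p}\frac{|\Delta(K)|_p}{\#\Aut(K)}\int_{(\cO_K/\Z_p)_{\rm prim}}|\ind_K(\xi)|_p^{-1/2}d\xi .
\end{multline*}

\begin{Theorem}\label{th:main}
For every $\Sigma$, the product above converges and $C_{3/4}(\Sigma)>0$. There is a constant $C'_{3/4}(\Sigma)$ such that, for every $\psi$ and every $\eps>0$,
\begin{align*}
N_\Sigma(\psi,X)={}&C_1(\Sigma)\wt\psi(1)X+C_{5/6}(\Sigma)\wt\psi(5/6)X^{5/6}+C_{3/4}(\Sigma)\wt\psi(3/4)X^{3/4}\log X\\
&+\bigl(C_{3/4}(\Sigma)\wt\psi{}'(3/4)+C'_{3/4}(\Sigma)\wt\psi(3/4)\bigr)X^{3/4}+O(X^{19/26+\eps}).
\end{align*}
\end{Theorem}

Since $19/26=3/4-1/52$, the error in \eqref{eq:ST} has exact order $X^{3/4}\log X$ for every $\Sigma$ and every nonzero $\psi\geq0$. An expansion of this shape for the unsmoothed count, without values for the lower order constants, was conjectured by Yukie; see Cohen--Diaz y Diaz--Olivier \cite{CDO2}. In terms of Dirichlet series, our result reads as follows.

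\begin{Theorem}\label{th:dirichlet}
The series $\Phi_\Sigma(s)=\sum_{K\in F(\Sigma)}|\Delta(K)|^{-s}$ continues meromorphically to $\Re(s)>19/26$. In this region it has at most simple poles at $1$ and $5/6$, a double pole at $3/4$ with leading coefficient $C_{3/4}(\Sigma)$, and no other poles.
\end{Theorem}

The double pole is already present for rings. Let $V$ be the space of pairs $(A,B)$ of ternary quadratic forms, with coefficients $a_{ij}$ and $b_{ij}$. Its Shintani zeta functions $\xi_i(\phi;s)$, recalled in \S2.1, have poles of order at most two at $3/4$ by Sato--Shintani \cite{SS}. Yukie \cite{Yu} studied their principal parts, but, as noted in \cite{ST2}, that work does not determine the orders of the poles. For a function $\phi_p$ on $V(\Z_p)$, let $M_p(\phi_p)$ be its mean on the slice $a_{11}=a_{12}=0$, for the probability measure proportional to $|a_{22}b_{11}|_p^{-1/2}dx$. Put $n_i=\#\Aut(\R^{4-2i}\times\C^i)$.

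\begin{Theorem}\label{th:pole}
For $\phi=\prod_p\phi_p$ as in \S2.1, supported on $V(\wh\Z)$, and $i\in\{0,1,2\}$, we have
\[
\lim_{s\to3/4}(s-3/4)^2\xi_i(\phi;s)=\frac{\Gamma(1/4)^4\zeta(1/2)^2}{96\pi}\cdot\frac{\kappa_i}{n_i}\prod_pM_p(\phi_p).
\]
\end{Theorem}

\begin{Remark}
The smoothing is essential to our argument, so we do not prove Yukie's conjecture for the sharp count. We give no closed formula for $C'_{3/4}(\Sigma)$, and we do not expect $19/26$ to be optimal. Nothing is assumed about zeros of $L$-functions.
\end{Remark}

\subsection*{Outline of the proof}

To pass from rings to fields, one removes the orders of index divisible by $q$, with sign $\mu(q)$. As in \cite{BST,SST,ST1}, we count these orders through their overrings. Let $K$ be a quartic field with cubic resolvent $F$. For unramified $p$, the ring $\cO_K$ has $1+\lambda_F(p)+\lambda_K(p)$ subrings of index $p$, where $\lambda_F$ and $\lambda_K$ are the coefficients of $\zeta_F/\zeta$ and $\zeta_K/\zeta$. Even ideal bounds for the individual $q\leq Q$ from the functional equation, together with the trivial bound for $q>Q$, leave an error $Q^4+X/Q\gg X^{4/5}$. We therefore need cancellation in the sums of $\mu(q)\lambda_F(q)$ and $\mu(q)\lambda_K(q)$. Ahlquist \cite{Ah} has recently exploited cancellation of this kind for cubic fields. To pass $X^{3/4}$ we need a large saving, and we proceed as follows.
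\begin{itemize}
\item[(1)] In \S2 we detect maximality by an exact identity involving only functions modulo $p$.
\item[(2)] A field $F$ occurs with a multiplicity governed by $h_2(F)=\#\mathrm{Cl}(F)[2]$. The bound $h_2(F)\ll|\Delta(F)|^{0.2785}$ of \cite{BSTTTZ} is too weak for us, as is the resulting bound $O(X^{0.7785})$ for $A_4$-fields. In \S3 we prove the average bounds that we need.
\item[(3)] In \S4 we prove large sieve inequalities. In the critical range they give square-root cancellation, on average, in the sum of $\mu(q)\lambda_F(q)$.
\item[(4)] In \S5 we treat the algebras that are not $S_4$-fields.
\item[(5)] In \S6 we prove Theorem \ref{th:pole} by cutting the cusp into ten simplicial cones. The double pole comes from a single edge.
\end{itemize}
These steps are combined in \S7.

\section{Background and preliminary results}

Throughout, $\sigma=\Re(s)$, $\theta=19/26$, and
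\[
P(s)=(s-1)^4(s-5/6)^2(s-3/4)^2 .
\]
We may assume that $\Sigma_\infty$ has one element. Let $S$ be a finite set of primes containing those below $100$ and those at which $\Sigma$ imposes a condition. The value of $\eps$ may change from line to line, and implied constants may depend on $\eps$, $\Sigma$ and $\psi$.

\subsection{Rings and their zeta functions}

We need rings of both ranks $d\in\{3,4\}$. For $d=3$, let $V$ be the space of binary cubic forms and let $G=\GL_2$, with the twisted action. For $d=4$, let $V$ be as above and let $G=\{(g_2,g_3)\in\GL_2\times\GL_3:\det g_2\det g_3=1\}$. The integral orbits parametrize cubic rings and quartic rings with a cubic resolvent, respectively.

We use the following facts from \cite{B1}. If $Q$ is the quartic $\Z_p$-algebra attached to $x=(A,B)$, then on $Q/\Z_p$ we have
\begin{equation}\label{eq:index}
\begin{aligned}
\det(1,\xi,\eta,\xi\eta)&=\pm\bigl(A(\xi)B(\eta)-A(\eta)B(\xi)\bigr),\\
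\ind_x(\xi):=\det(1,\xi,\xi^2,\xi^3)&=\pm4\det\bigl(B(\xi)A-A(\xi)B\bigr).
\end{aligned}
\end{equation}
If $k$ is maximal such that $Q=\Z_p+p^kQ'$ for a ring $Q'$, then $Q$ has $1+p+\dots+p^k$ resolvents. Moreover $k\geq1$ exactly when $A$ and $B$ are dependent modulo $p$.

Let $K$ be an \'etale $\Q_p$-algebra of degree $d$, and let $x_K\in V(\Z_p)$ correspond to $\cO_K$. For a $G(\Z_p)$-invariant Schwartz--Bruhat function $\phi$ on $V(\Q_p)$, put
\[
Z_p(\phi,K;s)=\sum_{g\in G(\Z_p)\backslash G(\Q_p)}\phi(gx_K)\,|\Delta(gx_K)/\Delta(x_K)|_p^s .
\]
The usual Jacobian computation gives
\begin{equation}\label{eq:mass}
\int_{G(\Q_p)x_K}\phi(x)\,dx=\frac{\#G(\F_p)}{p^{\dim G}}\cdot\frac{|\Delta(K)|_p}{\#\Aut(K)}\,Z_p(\phi,K;1).
\end{equation}
If $\phi$ is supported on $V(\Z_p)$, then $Z_p$ is the sum of $\phi\cdot[\cO_K:Q]^{-2s}$ over the orders $Q\subset\cO_K$, together with their resolvents if $d=4$. The number $c_j$ of terms of index $p^j$ satisfies
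\begin{equation}\label{eq:orders}
c_1\ll1,\qquad c_j\ll p^{\lfloor j/2\rfloor+\eps j},\qquad c_2\ll p^\eps\ \text{ if $K$ is unramified}.
\end{equation}
See \cite{DW} for $d=3$, and \cite{Na} and \cite[Corollary 11.3]{ST1} for $d=4$.

Write $\one$ for the characteristic function of $V(\Z_p)$, and let $\phi=\prod_p\phi_p$ with $\phi_p=\one$ for almost all $p$. The Shintani zeta function is the sum of $\phi(x)|\Delta(x)|^{-s}/\#\mathrm{Stab}(x)$ over the $G(\Z)$-orbits of $x\in V(\Q)$ whose algebra is \'etale with $i$ complex places. Grouping orbits by their algebras gives
\begin{equation}\label{eq:xi}
\xi_i(\phi;s)=\sum_K\frac{|\Delta(K)|^{-s}}{\#\Aut(K)}\prod_pZ_p(\phi_p,K_p;s).
\end{equation}
Identify $V$ with its dual by the standard pairing, which is perfect over $\Z_p$ for $p>3$. By the theory of Sato--Shintani \cite{SS,Sa} (see \cite{ST1} and \cite{TT} for these two spaces), $P(s)\xi_i(\phi;s)$ is entire of finite order. Moreover $\xi_i(\phi;1-s)$ is a linear combination of the $\xi_j(\wh\phi;s)$, whose coefficients are independent of $\phi$ and grow polynomially on $\sigma=1+\eps$.

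\subsection{A convexity bound}

An \'etale $\Q$-algebra $K$ of degree $d$ has a resolvent algebra $F$ of degree $d-1$, and $\Delta(K)=n_K^2\Delta(F)$. By class field theory (see \cite{Ba,BBP}),
\begin{equation}\label{eq:baily}
\#\{K\text{ with given $F$ and $n_K=n$}\}\ll h(F)\,|n\Delta(F)|^\eps,
\end{equation}
where $h(F)$ is $\#\mathrm{Cl}(F)[3]$ for $d=3$ and $h_2(F)$ for $d=4$. The sum of $h(F)$ over $|\Delta(F)|\leq Y$ is $O(Y^{1+\eps})$, by \cite{DH,B2} and genus theory. Hence $\sum_Kn_K|\Delta(K)|^{-1-\eps}$ converges.

For $p\notin S$, put $\wgt(K_p)=1$ if $K_p$ is unramified, $\wgt(K_p)=p^2$ if $p\mid n_K$, and $\wgt(K_p)=p$ otherwise. For squarefree $q$ prime to $S$, put $W(q)=\sum_K|\Delta(K)|^{-1-\eps}\prod_{p\mid q}\wgt(K_p)$. Summing over $q$ first, we obtain
\begin{equation}\label{eq:W}
\sum_qW(q)q^{-1-\eps}\ll\sum_K2^{\omega(\Delta(K))}n_K|\Delta(K)|^{-1-\eps}<\infty .
\end{equation}
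Define $\|\phi_p\|=\max_KZ_p(|\phi_p|,K;1)/\wgt(K)$.

\begin{proposition}\label{prop:convex}
Fix $\phi_p$ for $p\in S$, and let $\phi_p=\one$ for the other $p\nmid q$. For $p\mid q$, suppose that $\phi_p$ is a function on $V(\Z_p)$ defined modulo $p^2$, with $\|\phi_p\|\ll p^{a_p}$ and $\|\wh\phi_p\|\ll p^{b_p}$ for bounded $a_p,b_p$. Then for $0<\sigma\leq2$ and $\sigma'=\min(\sigma,1)$,
\[
P(s)\xi_i(\phi;s)\ll(1+|s|)^{O(1)}W(q)\,q^{O(\eps)}\prod_{p\mid q}p^{a_p\sigma'+b_p(1-\sigma')}.
\]
\end{proposition}
\begin{proof}
For $\sigma\geq1+\eps$ this follows from \eqref{eq:orders} and \eqref{eq:xi}. Since $\wh\phi_p$ is supported on $p^{-2}V(\Z_p)$, we have $Z_p(|\wh\phi_p|,K;1+\eps)\leq p^{24\eps}Z_p(|\wh\phi_p|,K;1)$. So the functional equation gives the bound on $\sigma=-\eps$. Now apply Phragm\'en--Lindel\"of.
\end{proof}

\begin{lemma}\label{lem:norm}
Let $p\notin S$. If $d=3$, then $\|\phi\|\ll\int|\phi|$. If $d=4$, then $\|\phi\|\ll\int|\phi|+p\int_{\mathcal X}|\phi|$, where $\mathcal X\subset V(\Q_p)$ is the set of points whose algebra has splitting type $(1^31)$ or $(1^4)$. If $d=4$ and $\phi$ is a function on $V(\Z_p)$ defined modulo $p$, then $\|\wh\phi\|\ll p^6\|\phi\|_{L^2}$.
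\end{lemma}
\begin{proof}
We have $\wgt(K)=|\Delta(K)|_p^{-1}$, except on $\mathcal X$, where $\wgt(K)$ is smaller by a factor $p$. The first two claims thus follow from \eqref{eq:mass}. By \eqref{eq:mass} and \eqref{eq:orders}, $\mathcal X$ occupies a proportion $O(p^{-2})$ of $p^{-1}V(\Z_p)$. The last claim follows by Cauchy--Schwarz and Plancherel.
\end{proof}

For $d=3$, let $\Lambda(f)$ be one less than the number of roots of $f\in V(\Z_p)$ in $\PP^1(\F_p)$. Then $\Lambda+\one$ is a sum of $p+1$ characteristic functions of lattices. Lemma \ref{lem:norm} and Plancherel therefore give
\begin{equation}\label{eq:Lambda}
\|\Lambda\|,\ \|\Lambda^2\|\ll1,\qquad\|\wh\Lambda\|\ll p,\qquad\|\wh{\Lambda^2}\|\ll p^2 .
\end{equation}

\subsection{An identity detecting maximal quartic rings}

Let $d=4$, $p\notin S$ and $T=p^{-2s}$. For $x\in V(\Z_p)$ with ring $Q$, let $m_j(x)$ be the sum of $\mu(\mathcal A,Q/pQ)$ over the unital subalgebras $\mathcal A\subset Q/pQ$ of codimension $j$. Here $\mu$ is the M\"obius function of the lattice of subalgebras. Let $z(x)$ be the number of common zeros of $A$ and $B$ in $\PP^2(\F_p)$. Define functions on $V(\Z_p)$ by
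\[
\alpha=-m_1-z,\qquad\beta=z-\one,\qquad\gamma=m_2 .
\]
Put $e_p(x)=1-x-px^3(1-x)(1-px)(1-p^2x)$ and
\[
\Psi_p(x_1,x_2,x_3,x_4)=e_p(x_1)\one-x_2\alpha-x_3\beta+x_4^2\gamma+x_4^3(\alpha+\beta-\gamma).
\]

\begin{lemma}\label{lem:identity}
We have $Z_p(\Psi_p(T,T,T,T),K;s)=1$ for every $K$.
\end{lemma}
\begin{proof}
Every maximal proper suborder of $Q$ contains $pQ$, by Nakayama's lemma. Also $\mu(Q',Q)=0$ unless $Q'$ is an intersection of such suborders. Hence
\[
m(Q):=\sum_jm_jT^j=\sum_{Q'\subset Q}\mu(Q',Q)[Q:Q']^{-2s},
\]
and M\"obius inversion gives $\sum_{Q\subset\cO_K}m(Q)[\cO_K:Q]^{-2s}=1$.

The sum $Z_p(m,K;s)$ differs from this only at the rings $Q=\Z_p+pQ'$. The multiplicity of such a ring exceeds $1$ by $p$ times the number of resolvents of $Q'$. Every subspace of $Q/pQ$ containing $1$ is then a subalgebra, so $m(Q)=(1-T)(1-pT)(1-p^2T)$. Thus
\[
Z_p(m,K;s)=1+pT^3(1-T)(1-pT)(1-p^2T)Z_p(\one,K;s).
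\]
Since $m_0=1$ and $\sum_jm_j=0$, we have $m_3=\alpha+\beta-\gamma$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:local}
Let $\sigma\geq5/7$, and abbreviate $Z_p(\phi,K;s)$ to $Z(\phi)$.
\begin{itemize}
\item[{\rm(a)}] For every $K$ we have $Z(\one)=1+O(|T|)$, $Z(\alpha)\ll1$, $Z(\beta)\ll1$ and $Z(\gamma)\ll p$.
\item[{\rm(b)}] If $K$ is unramified with cubic resolvent $F$, then $Z(\gamma)\ll1$ and
\begin{gather*}
Z(\one)=1+(1+\lambda_F(p)+\lambda_K(p))T+O(|T|/p),\\
Z(\alpha)=\lambda_F(p)+O(1/p),\qquad Z(\beta)=\lambda_K(p)+O(1/p).
\end{gather*}
\item[{\rm(c)}] We have $\|\alpha\|,\|\beta\|,\|\gamma\|\ll1$, while $\|\wh\alpha\|\ll p^3$, $\|\wh\beta\|\ll p^2$ and $\|\wh\gamma\|\ll p^7$.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{eq:index}, $-m_1$ counts the lines $\ell\subset\PP^2_{\F_p}$ on which $A$ and $B$ become dependent. So
\begin{equation}\label{eq:m1}
-m_1=\#\{(\ell,[a:b]):(aA+bB)|_\ell=0\}-p\,\#\{\ell:A|_\ell=B|_\ell=0\}.
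\end{equation}
Next, $\gamma$ is the sum over two-dimensional subalgebras of one less than the number of three-dimensional subalgebras containing them. Hence $|\gamma|\leq(p+1)|m_1|+p^2+p+1$. This gives the following bounds.
\begin{itemize}
\item Always $\alpha,\beta\ll p^2$ and $\gamma\ll p^3$.
\item If $A,B$ are independent modulo $p$, then $\alpha,\beta\ll p$ and $\gamma\ll p^2$. This covers all orders of index at most $p^2$, and all but a proportion $O(p^{-5})$ of $V(\F_p)$.
\item If $Q$ is maximal, then $Q\otimes\overline\F_p$ is monogenic. It follows that $\alpha,\beta\ll1$, that there are $O(p)$ two-dimensional subalgebras, and that $\gamma\ll p$.
\item If $Q\otimes\overline\F_p$ has at least three maximal ideals, then $\alpha,\beta,\gamma\ll1$. This covers orders of index at most $p$ in unramified algebras, and all but a proportion $O(p^{-2})$ of $V(\F_p)$.
\end{itemize}
For an unramified maximal order, $z$ and $-m_1$ count the embeddings and the pairs of embeddings fixed by Frobenius. So $\beta=\lambda_K(p)$ and $\alpha=\lambda_F(p)$ there. By \eqref{eq:orders}, $\sum_{j\geq3}c_j|T|^j\ll p^{1+\eps}|T|^3\ll p^{-3}$. Parts (a) and (b) and the first claim of (c) now follow term by term. We also get $\|\gamma\|_{L^2}\ll p$, so $\|\wh\gamma\|\ll p^7$ by Lemma \ref{lem:norm}.

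Let $L_1$, $L_2$ and $L_3$ be the lattices on which $p$ divides, respectively,
\[
a_{11},b_{11};\qquad a_{11},a_{12},a_{22};\qquad a_{11},a_{12},a_{22},b_{11},b_{12},b_{22}.
\]
The function $z$ is a sum of $O(p^2)$ $G(\Z_p)$-translates of $1_{L_1}$. By \eqref{eq:m1}, $m_1$ is a combination of translates of $1_{L_2}$ and $1_{L_3}$ of total weight $O(p^3)$. The transform of $1_{L_k}$ is the uniform probability density on the dual lattice, where the listed coordinates range over $p^{-1}\Z_p$. By Lemma \ref{lem:norm}, it remains to show that $\mathcal X$ has probability $O(1/p)$ in each dual lattice.

In the three cases, consider the integral cubic forms $p\det(Ax+By)$, $\det(pAx+By)$ and $p^2\det(Ax+By)$. Modulo $p$, the first and third are general products of a linear and a quadratic form, and the second is a general multiple of $y$. So each has unit discriminant with probability $1-O(1/p)$. When it does, the cubic resolvent algebra is unramified, which excludes $\mathcal X$.
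\end{proof}

\section{Bounding $2$-torsion in the class groups of cubic fields}

The goal of this section is the following auxiliary result.

\begin{theorem}\label{th:torsion}
{\rm(a)} The cubic fields with $|\Delta(F)|\leq Y$ can be divided into sets $\mathcal F_1$ and $\mathcal F_2$ with
\[
\sum_{F\in\mathcal F_1}h_2(F)^2\ll Y^{1+\eps},\qquad\sum_{F\in\mathcal F_2}h_2(F)\ll Y^{5/6+\eps}.
\]
{\rm(b)} There are $O(X^{5/7+\eps})$ quartic $A_4$-fields of discriminant at most $X$.
\end{theorem}

\subsection{Small representatives}

Consider cubic fields $F$ with $|\Delta(F)|\asymp H^{12}$. An index form $f$ of $F$ identifies $\operatorname{Spec}\cO_F$ with the curve $f=0$ in $\PP^1_\Z$. Let $f(\vartheta,1)=0$ and $\mathfrak t=\cO_F+\vartheta\cO_F$, so that $\mathfrak t^2=\Z+\Z\vartheta+\Z\vartheta^2$. An integral binary form $g$ prime to $f$ cuts out the ideal $(g)_f=g(\vartheta,1)\mathfrak t^{-\deg g}$, of norm $|\Res(f,g)|$. We say that $g$ \emph{represents} the class $[g]$ of $g(\vartheta,1)$ in $F^\times/F^{\times2}$. Let $\Sel(F)$ be the group of classes with even valuation at every prime. Its order is at least $h_2(F)$.

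Given $t\geq1$, let $\|g\|$ denote, in this section, the Euclidean norm of the coefficients of $g(tx,y/t)$. It is multiplicative up to constants. Fix a large compact set $\Omega$ of real cubic forms of nonzero discriminant, and call $f$ \emph{reduced} if $H^{-3}f(tx,y/t)\in\Omega$. By reduction theory, each $F$ has an index form $f$ and a power of two $t$ such that the $t^2$ forms $f(x+ny,y)$ with $0\leq n<t^2$ are reduced. These substitutions change norms by bounded factors. Since $f(1,0)\neq0$, we have $t\ll H$. We fix $H$ and $t$, at the cost of logarithms.

As in \cite{BSTTTZ}, Minkowski's theorem gives small representatives. If $(\delta)=\mathfrak b^2$ and $\zeta\in\mathfrak t\mathfrak b^{-1}$, then $\delta\zeta^2=Q(\vartheta,1)$ for an integral quadratic form $Q$. Evaluate $Q(tx,y/t)$ at the three roots of $f(tx,y/t)$, scaled to unit vectors. The largest absolute value is $\asymp\|Q\|$, and the product of the three is $\asymp H^{-6}N((Q)_f)$. So some $\zeta\neq0$ makes all three $\ll(H^{-6}|\Delta(F)|)^{1/3}\asymp H^2$.

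For $c\in\Sel(F)$, let $Q_c$ be an integral quadratic form of least norm representing $c$. Then $H^{-2}\ll\|Q_c\|\ll H^2$, and the content of $Q_c$ is squarefree. The content also divides $\Delta(F)$, because an unramified prime dividing the square ideal $(Q_c)_f$ divides it twice.

\subsection{Cubic forms with two given representatives}

Write $R^*$ for the squarefree integer such that $|R|/R^*$ is a square.

\begin{lemma}\label{lem:repel}
Let $Q,Q'$ be primitive integral quadratic forms of norm $H^{O(1)}$ such that $g=QQ'$ has nonzero discriminant, and put $R=\Res(Q,Q')$. Let $0<\nu\ll H^6/\|g\|$. The number of reduced index forms $f$ such that $(g)_f$ is a square, and no integral quadratic form of norm less than $\nu$ represents $[g]$, is
\[
\ll H^\eps\Bigl(\frac{H^6}{\nu\|g\|}\Bigr)^{3/2}\frac{\|g\|}{\sqrt{R^*}} .
\]
\end{lemma}
\begin{proof}
We divide the forms $f$ into this many classes, in three steps. We then show that no class contains two distinct forms $f$ and $\tilde f$.

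\smallskip\noindent{\bf Step 1: A square root.}
Let $Z\subset\PP^1_\Z$ be the finite flat scheme $g=0$, and let $E$ be the ring of functions on $Z_\Q$. It is a product of fields of degree at most $2$. At each closed point, $f$ and $g$ have even intersection number. So $\tilde f/f\in E^\times$ has even valuation at all primes not dividing $\disc g$. By genus theory, after dividing into $O(H^\eps)$ classes we may write $f=f_0\eta_f^2$ on $Z_\Q$, with $f_0$ fixed and $\eta_f\in E^\times$.

Put $\eta=\eta_{\tilde f}/\eta_f$. Restriction identifies integral cubic forms with $H^0(Z,\cO(3))$. So there is a unique rational cubic form $U$ equal to $\eta f$ on $Z_\Q$, and
\begin{equation}\label{eq:U}
f\tilde f-U^2=gQ''
\end{equation}
for a rational quadratic form $Q''$. If $\tilde f\neq\pm f$, then $Q''\neq0$, and evaluation at $\vartheta$ shows that $-Q''$ represents $[g]$. It therefore suffices to arrange that $Q''$ is integral and that $\|Q''\|<\nu$.

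\smallskip\noindent{\bf Step 2: Integrality.}
By Gauss's lemma, it suffices that $\eta f$ be regular at each closed point $z$ of $Z$. Away from $\disc g$ this holds because $Z$ is normal there and $(\eta f)^2=f\tilde f$. There remain $O(\omega(\disc g))$ points, so a bounded loss at each of them is harmless.

Let $(\cO,\mathfrak m)$ be the completed local ring of $\PP^1_\Z$ at such a point $z$, and put $Nz=\#\cO/\mathfrak m$. Let $i$ and $i'$ be the intersection numbers of $f$ with $Q$ and $Q'$ at $z$, and write $i+i'=2n$. Only $O(H^\eps)$ integers up to $H^{O(1)}$ are composed of primes dividing $\disc g$. We may therefore fix all the $i$ and $i'$ at a cost of $H^\eps$.

Next we fix the ideal $\fJ=(f)+\mathfrak m^n$. Suppose that $n\geq1$ and, say, $i\geq i'$. The curve $f=0$ is regular, so $\fJ$ is determined by its first $n$ infinitely near points $z=z_1,\dots,z_n$. By Noether's formula, $i$ is the sum of the multiplicities of the strict transforms of $Q$ at $z_1,z_2,\dots$. These multiplicities are nonincreasing and at most $2$. Hence the first $\lceil i/2\rceil$ points lie on the strict transforms of $Q$, which leaves at most two choices for them. The remaining $\lfloor i'/2\rfloor$ points have $O(Nz^{\lfloor i'/2\rfloor})$ choices. The length of $\cO/(Q,Q')$ is at least that of $\cO/(f,Q,Q')$, which is $i'$. So $\prod_zNz^{\min(i,i')}$ divides $R$, and fixing every $\fJ$ costs $O(H^\eps\sqrt{|R|/R^*})$.

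View $\fJ$ as an ideal of $\mathcal R=\cO/(g)$. If $n\geq1$, then $\mathcal R/f\mathcal R$ is a quotient of length $2n$ of a discrete valuation ring, in which the image of $\fJ$ is its own annihilator. Hence $(\mathcal R:\fJ)=f^{-1}\fJ$, and this also holds for $n=0$. The same applies to $\tilde f$. So $\eta^2=\tilde f/f$ is a unit of the order $\mathcal E=(\fJ:\fJ)$ in $E_z=\mathcal R\otimes\Q$. The $2$-torsion of the finite group $\cO_{E_z}^\times/\mathcal E^\times$ has order at most $\#(\cO_{E_z}^\times/\cO_{E_z}^{\times2})\ll1$. After a bounded further subdivision we have $\eta\in\mathcal E$, and then $\eta f\in\fJ\subset\mathcal R$.

\smallskip\noindent{\bf Step 3: Size.}
Substitute $(tx,y/t)$, apply a rotation from a fixed finite list, and fix the sign of the leading coefficient of $f$. The last choice rules out $\tilde f=-f$. After rescaling and dehomogenizing, we may assume that $f=\prod_j(x-\rho_j)$, $\tilde f=\prod_j(x-\tilde\rho_j)$, $Q$, $Q'$ and $g=\prod_i(x-\tau_i)$ are monic with bounded roots, and that the $\rho_j$ are $\gg1$ apart. Put $\varepsilon_0=c_0(\nu\|g\|/H^6)^{1/2}$, with the original value of $\|g\|$ and a small constant $c_0$. We need the rescaled $Q''$ to be $O(\varepsilon_0^2)$.

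Since $\Res(f,g)$ was a nonzero integer, each $|\rho_j-\tau_i|$ is at least $H^{-O(1)}$. Fix their dyadic sizes, and put $d_j=\min_i|\rho_j-\tau_i|$. Fix the number of real roots, and subdivide so that
\[
\delta_j:=|\rho_j-\tilde\rho_j|\leq\min\bigl(d_j/10,\ \varepsilon_0|g(\rho_j)|^{1/2}\bigr).
\]
This takes $\ll\prod_j(1+d_j\varepsilon_0^{-1}|g(\rho_j)|^{-1/2})$ classes, where a conjugate pair of roots accounts for two factors.

Put $M_j=\max(|Q(\rho_j)|,|Q'(\rho_j)|)\ll1$. Both $|Q(\rho_j)|$ and $|Q'(\rho_j)|$ are at least $d_j^2$, so $d_j|g(\rho_j)|^{-1/2}\leq M_j^{-1/2}$. The resultant of $Q$ and $Q'$ is a polynomial with bounded coefficients in the six values $Q(\rho_j),Q'(\rho_j)$. It vanishes whenever $Q(\rho_j)=Q'(\rho_j)=0$ for some $j$, so it is $O(M_1M_2M_3)$. In the original notation, this says $M_1M_2M_3\gg|R|/\|g\|^2$. This step therefore costs $O(H^\eps\varepsilon_0^{-3}\|g\|\,|R|^{-1/2})$, and the total number of classes is as claimed.

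The function $h=f\prod_j\sqrt{(x-\tilde\rho_j)/(x-\rho_j)}$, with principal branches, is holomorphic outside the disjoint discs $|x-\rho_j|<2\delta_j$, and $h^2=f\tilde f$. Confine each $\arg\eta_f(\tau_i)$ to a short arc, at bounded cost. Then $U(\tau_i)=h(\tau_i)$ for all $i$. So $\Xi=(h-U)/g$ is holomorphic outside the discs and vanishes at infinity. As $U/g$ is holomorphic on the discs, Cauchy's formula gives, on a large fixed circle,
\[
\Xi(x)=\sum_j\frac1{2\pi i}\oint_{|\zeta-\rho_j|=2\delta_j}\frac{h(\zeta)\,d\zeta}{g(\zeta)(x-\zeta)}\ll\sum_j\frac{\delta_j^2}{|g(\rho_j)|}\ll\varepsilon_0^2 .
\]
By \eqref{eq:U}, $Q''=\Xi\cdot(2h-g\Xi)\ll\varepsilon_0^2$ on that circle, as required.
\end{proof}

\begin{lemma}\label{lem:sumR}
Let $u\ll H^2$ and $\delta>0$. The sum of $(R^*)^{-1/2}$ over primitive $Q,Q'$ with norms in $[u,uH^\delta]$ and $R=\Res(Q,Q')\neq0$ is $\ll u^4t^2H^{O(\delta)}$.
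\end{lemma}
\begin{proof}
The $2\times2$ minors of the coefficient matrix of $Q,Q'$ form a vector $mJ$, with $m\geq1$ and $J=(J_0,J_1,J_2)$ primitive. We have $R=m^2(J_1^2-J_0J_2)$. The integral forms in the span of $Q$ and $Q'$ make up a lattice whose covolume is the length of $(t^2J_0,J_1,t^{-2}J_2)$. Let this length be $\asymp B$, so that $1\ll B\ll u^2H^{2\delta}$.

We omit factors $H^{O(\delta)}$. Given $J$, there are $O(u^2/B)$ choices for $m$, then $O(u^2/B)$ for the primitive vector $Q$, and then $O(1)$ for $Q'$. A nonzero value $r\ll B^2$ of $J_1^2-J_0J_2$ arises from $O(B^{1+\eps})$ vectors with $J_0J_2\neq0$, and from $O(Bt^2)$ others. Finally $\sum_{r\ll B^2}(r^*)^{-1/2}\ll B^{1+\eps}$. Multiply these bounds and sum over dyadic $B$.
\end{proof}

\begin{lemma}\label{lem:reducible}
There are $O(H^{10+\eps})$ pairs $(F,c)$ with $c\neq\pm1$ and $Q_c$ reducible.
\end{lemma}
\begin{proof}
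Write $Q_c=k\ell\ell_1$, with $k$ squarefree and $\ell,\ell_1$ primitive linear forms of norms $\asymp L\leq L_1$. Then $kLL_1\ll H^2$ and $L\gg1/t$. The factors are not proportional, since the only rational classes in $\Sel(F)$ are $\pm1$. So $r=|\Res(\ell,\ell_1)|$ satisfies $0<r\ll LL_1$. We count the reduced forms $f$ for given $k,\ell,\ell_1$.

Put $n=\Res(f,\ell)\ll(HL)^3$ and $n_1=\Res(f,\ell_1)\ll(HL_1)^3$. Modulo $r$, the integer $n_1$ is a fixed unit multiple of $n$. Let $e=(n,r)=(n_1,r)$. Since $(Q_c)_f$ is a square, we have $n=eby^2$ and $n_1=eb_1y_1^2$, where $b,b_1\mid kr$ and $k\mid bb_1$. Fix $e,b,b_1$. Given $y$, the integer $y_1$ lies in $O(H^\eps)$ classes modulo $r/e$. So the number of pairs $(n,n_1)$ is
\[
\ll H^\eps\frac{(HL)^{3/2}}{\sqrt{e|b|}}\Bigl(1+\frac{(HL_1)^{3/2}\sqrt e}{r\sqrt{|b_1|}}\Bigr)\ll\frac{H^{3+\eps}(LL_1)^{3/2}}{r\sqrt k},
\]
because $r\sqrt k\ll HL_1\ll(HL_1)^{3/2}$. The pair determines $f$ up to adding $\ell\ell_1$ times an integral linear form of norm $\ll H^3/(LL_1)$. This bound is $\gg t$, so there are $O(H^6/(LL_1)^2)$ such forms.

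Given $\ell$ and $r$, there are $O(L_1/L)$ forms $\ell_1$, and there are $O(1+L^2)$ forms $\ell$. For each $k$, $L$ and $L_1$, the total is therefore
\[
\ll H^{9+\eps}k^{-1/2}L_1^{1/2}L^{-3/2}(1+L^2)\ll H^{10+\eps}t^2/k .
\]
Sum over $k$, $L$ and $L_1$, and recall that each field gives $t^2$ forms $f$.
\end{proof}

\subsection{Proof of Theorem \ref{th:torsion}}

(a) Fix a small $\delta>0$. Put $F$ in $\mathcal F_2$ if a proportion at least $H^{-\delta}$ of $\Sel(F)$ is counted in Lemma \ref{lem:reducible}. That lemma gives the bound for $\mathcal F_2$. Fields with $\#\Sel(F)\leq H^\delta$ are harmless in $\mathcal F_1$.

Let $F$ be any other field. Divide $\Sel(F)$ into $O(1/\delta)$ consecutive ranges $\nu\leq\|Q_c\|<\nu H^\delta$. Choose the last nonempty range that is at least $16\tau(|\Delta(F)|)$ times as large as the union of the earlier ones, where $\tau$ is the divisor function. It contains a proportion $\gg H^{-\delta/2}$ of $\Sel(F)$. So for large $H$, at least half of its forms are irreducible. Among these, choose the most frequent content $k$.

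We obtain a set $\mathcal C$ of $\gg H^{-\delta}\#\Sel(F)$ classes, which is at least eight times as large as the union of the earlier ranges. For large $H$, at least half of the pairs $c,c'\in\mathcal C$ therefore satisfy $Q_c\neq\pm Q_{c'}$ and $\|Q_{cc'}\|\geq\nu$. For such a pair, Lemma \ref{lem:repel} applies to $Q=Q_c/k$ and $Q'=Q_{c'}/k$, since $[QQ']=cc'$. It also applies to the $t^2$ translates of $(f,Q,Q')$, after changing $\nu$ by a constant factor.

Put $u=\nu/k$. By Lemmas \ref{lem:repel} and \ref{lem:sumR}, the fields with given $\nu$ and $k$ satisfy
\[
t^2\sum_F\#\Sel(F)^2\ll H^{O(\delta)}\Bigl(\frac{H^6}{\nu u^2}\Bigr)^{3/2}u^2\cdot u^4t^2=H^{9+O(\delta)}\nu^{3/2}k^{-3}t^2 .
\]
Since $\nu\ll H^2$, summing over $\nu$ and $k$ proves (a).

\smallskip
(b) By \eqref{eq:baily}, it suffices to show that $\sum\#\Sel(F)\ll H^{60/7+\eps}$, where the sum is over the $O(H^6)$ cyclic cubic fields with $\Delta(F)\asymp H^{12}$. Such a field has an index form fixed by $\varsigma:(x,y)\mapsto(y,-x-y)$. This form is reduced with $t=1$, and $\varsigma$ induces a generator of the Galois group.

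Write $Q_c=kQ$ with $Q$ primitive, let $\|Q_c\|\asymp\nu$, and take $Q'=Q\circ\varsigma$. Then $[QQ']=c\,c^\varsigma=\pm c^{\varsigma^2}$, and all representatives of this class have norm $\gg\nu$. In the coordinate $z=x-e^{2\pi i/3}y$ we have $Q=a|z|^2+\Re(bz^2)$, with $a$ and $b$ in fixed lattices in $\Q$ and $\Q(\sqrt{-3})$. Up to constant factors,
\[
\disc Q=a^2-|b|^2,\qquad R=|b|^2(4a^2-|b|^2).
\]
One of these vanishes for only $O(H^{2+\eps})$ forms $Q_c$, which contribute $O(H^{8+\eps})$. Each nonzero value of $R$ arises from $O(H^\eps)$ forms $Q$. Hence $\sum_Q(R^*)^{-1/2}\ll H^\eps(\nu/k)^2$.

Lemma \ref{lem:repel}, summed over $k$, now bounds the number of remaining pairs $(F,c)$ by $H^{9+\eps}\nu^{-1/2}$. The trivial bound is $H^6\nu^3$. The smaller of the two is $O(H^{60/7+\eps})$.\qed

\section{Bounding sums of Artin coefficients}

For an $S_n$-field $K$ of degree $n$, let $\rho_K$ be its standard representation, so that $\lambda_K=\lambda_{\rho_K}$. A \emph{polynomial of length $N$} is a sum
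\[
D(\rho)=\sum_{n\leq 2N}a_n\lambda_\rho(n),\qquad|a_n|\leq n^{-1/2},
\]
over squarefree $n$ prime to $S$, with $a_n$ independent of $\rho$. We prove the following estimate.

\begin{theorem}\label{th:bilinear}
Let $Y,N,M,R\geq1$ and $X=Y(NMR)^2$, and suppose that $N^4M^3R^4\gg X^\theta$. If $D$ and $D'$ are polynomials of lengths $N$ and $M$, then
\[
(NMR)^{1/2}\sum_{|\Delta(K)|\leq Y}|D(\rho_F)D'(\rho_K)|\ll X^{\theta+\eps},
\]
where $K$ runs over $S_4$-quartic fields and $F$ is the cubic resolvent of $K$.
\end{theorem}

\subsection{Two large sieve inequalities}

The first inequality is a version for Artin representations of a large sieve of Pascadi--Thorner \cite{PT}, whose positivity argument we follow.

\begin{lemma}\label{lem:RS}
Let $n\in\{2,3,4\}$, fix $k\geq1$, and let $D$ have length $N$. Then the sum of $|D(\rho_K)|^{2k}$ over $S_n$-fields of degree $n$ with $|\Delta(K)|\leq Y$ is $\ll(NY)^\eps(N^k+Y^n)$.
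\end{lemma}
\begin{proof}
There are $O(Y)$ representations $\rho$ here. They are irreducible, real, monomial and pairwise distinct. So for $\rho\neq\rho'$, the function $L(s,\rho\otimes\rho')$ is a product of Hecke $L$-functions of nontrivial characters, of total conductor at most $Y^{2(n-1)}$. Shifting to $\sigma=\eps$ gives
\[
\sum_m\lambda_{\rho\otimes\rho'}(m)e^{-m/N}\ll N^\eps Y^{n-1+\eps}.
\]
For $\rho=\rho'$ this sum is $O(N^{1+\eps})$.

The coefficient of $p^{-js}$ in $\log L(s,\rho\otimes\rho')$ is $1/j$ times the mean of $\operatorname{tr}\rho\operatorname{tr}\rho'$ over a coset of inertia. It is thus a positive semidefinite matrix in $(\rho,\rho')$. By Schur's product theorem, so is $\lambda_{\rho\otimes\rho'}(m)$ for every $m$. For squarefree $m$, this matrix dominates $\lambda_\rho(m)\lambda_{\rho'}(m)$, by Cauchy--Schwarz on a product of such cosets. Hence
\[
\sum_{m\leq 2N}\mu^2(m)\Bigl|\sum_\rho b_\rho\lambda_\rho(m)\Bigr|^2\ll(NY)^\eps(N+Y^n)\sum_\rho|b_\rho|^2 .
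\]
Duality gives the case $k=1$.

In general, expand $D^k$ and write each index as $uv$, with $u$ powerful and $v$ squarefree and prime to $u$. The terms with given $u$ are $O(N^\eps u^{-1/2})$ times a polynomial of length $O(N^k)$. Minkowski's inequality in $u$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:cubicLS}
If $D$ has length $N$, then the sum of $|D(\rho_F)|^2$ over $S_3$-cubic fields with $|\Delta(F)|\leq Y$ is $\ll(NY)^\eps(Y+N^3)$.
\end{lemma}
\begin{proof}
Fix a small $\delta>0$. Suppose that no prime in $[Y^\delta,2Y^\delta]$ is inert in $F$. Then $\lambda_F(p)=1+\chi(p)$ at the unramified primes of this interval, where $\chi$ is the character of the quadratic resolvent. So one of the sums $\sum\lambda_F(p)p^{-1/2}$ and $\sum\chi(p)p^{-1/2}$ is $\gg Y^{\delta/2}/\log Y$ in absolute value. By Lemma \ref{lem:RS} with $k=\lceil3/\delta\rceil$, this happens for only $O(Y^\eps)$ fields $F$ or characters $\chi$. By \eqref{eq:baily}, each $\chi$ belongs to $O(Y^{1/2+\eps})$ fields. These fields contribute $\ll Y^{1/2+\eps}N^{1+\eps}$, which is acceptable.

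We may therefore fix an inert prime $p_0\asymp Y^\delta$. As in \cite{SST}, it serves to exclude reducible forms. Splitting $D$ in two, we may assume that its indices are prime to $p_0$. Let $\iota$ be the characteristic function of the forms that are irreducible modulo $p_0$, and let $\Lambda_n$ be the product of the functions $\Lambda$ at the primes dividing $n$. Then $\Lambda_n=\lambda_F(n)$ on maximal orders. By positivity, our sum is at most
\[
\sum_i\sum_{m,n}a_m\overline{a_n}\,\frac1{2\pi i}\int_{(2)}\xi_i(\iota\Lambda_m\Lambda_n;s)\,e\,\Gamma(s)Y^sds .
\]
Shift to $\sigma=\eps$. By Proposition \ref{prop:convex}, \eqref{eq:Lambda} and \eqref{eq:W}, the new integrals contribute
\[
\ll Y^{O(\delta)}N^\eps\sum_{m,n}(mn)^{1/2}W([m,n])\ll Y^{O(\delta)}N^{3+\eps}.
\]

We cross simple poles at $1$ and $5/6$, whose residues are known \cite{DW,TT}. For $\phi$ supported on forms irreducible modulo $p_0$, the first is a constant times the mean of $\phi$. The second is a constant times the product of the means of the $\phi_p$ for the probability measures proportional to $|f(1,0)|_p^{-2/3}df$. The two means of $\Lambda$ are $1/p$ and $p^{-1/3}$, and those of $\Lambda^2$ are $O(1)$. So the poles contribute $\ll N^\eps(Y+Y^{5/6}N^{1/3})\ll N^\eps(Y+N^2)$.
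\end{proof}

\subsection{Proof of Theorem \ref{th:bilinear}}

We omit factors $X^\eps$. Put $m=|D(\rho_F)|/\sqrt N$ and $m'=|D'(\rho_K)|/\sqrt M$, which are both $O(1)$, and write $\E=Y^{-1}\sum_K$. The quantity to be bounded is $(XY/R)^{1/2}\E(mm')$. It suffices to prove either of
\[
\text{(A)}\quad Y^{1/2}\E(mm')\ll X^{3/13},\qquad\qquad\text{(B)}\quad\E(mm')\ll N^{-9/19}M^{-2/19}.
\]
Indeed $1/2+3/13=\theta$, and (B) gives the bound $X(N^4M^3R^4)^{-7/19}\ll X^\theta$.

By \eqref{eq:baily}, Theorem \ref{th:torsion}(a) and Cauchy--Schwarz, followed by Lemma \ref{lem:cubicLS},
\begin{equation}\label{eq:Em}
\E(m)\ll\Bigl(\frac1Y\sum_{|\Delta(F)|\leq Y}m^2\Bigr)^{1/2}+Y^{-1/6}\ll N^{-1/2}+NY^{-1/2}.
\end{equation}
Here $Y^{-1/6}$ is absorbed, being a weighted geometric mean of the last two terms.

Suppose first that $N\geq X^{3/13}$. Then $Y\leq X^{7/13}$ and $Y^3\leq N^7$. Lemma \ref{lem:RS} gives $\sum_Fm^{14}\ll1$, and so $\sum_Fm^2\ll Y^{6/7}$. The first bound in \eqref{eq:Em} now gives $Y^{1/2}\E(m)\ll Y^{3/7}$, and (A) holds. If $Y^{1/3}<N<X^{3/13}$, then (A) is immediate from \eqref{eq:Em}.

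There remains the case $N^3\leq Y$, where $\E(m)\ll N^{-1/2}$. If $M\leq X^\eps$, then (B) holds. Otherwise write $M=Y^\kappa$ and let $k=\lceil4/\kappa\rceil$, which is bounded in terms of $\eps$. Lemma \ref{lem:RS} gives $\E(m'^{2k})\ll1/Y$, so H\"older's inequality yields
\[
\E(mm')\ll N^{-1/2}(N^{1/2}/Y)^{1/2k}.
\]
If $\kappa>8/17$, then $k\leq9$ and $Y\leq X^{17/33}$. So $Y^{1/2}\E(mm')\ll Y^{4/9}\leq X^{68/297}$, and (A) holds. If $\kappa\leq8/17$, we may replace $1/2k$ by the smaller number $\kappa/(8+2\kappa)$. This lies between $2\kappa/19$ and $1/19$, and (B) follows.\qed

\section{Counting algebras that are not $S_4$-fields}

\begin{proposition}\label{prop:nonS4}
For $p\notin S$, let $w_p(K_p;s)=1+O(p^{-2\sigma})$ be holomorphic in $\sigma>5/7$. Suppose that for unramified $K_p$ with cubic resolvent $F_p$ we have
\[
w_p(K_p;s)=1+a_p+b_p\lambda_F(p)+c_p\lambda_K(p)+O(p^{-1-2\sigma}),
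\]
where $a_p,b_p,c_p\ll p^{-2\sigma}$ are holomorphic in $s$ and independent of $K_p$. Then the series
\[
\sum_K\frac{|\Delta(K)|^{-s}}{\#\Aut(K)}\prod_{p\notin S}w_p(K_p;s),
\]
over the \'etale quartic algebras that satisfy $\Sigma$ and are not $S_4$-fields, continues to $\sigma>5/7$ with poles at most at $1$ and $5/6$. Its product with $P(s)$ is $\ll(1+|s|)^{O(1)}$ for $5/7+\eps\leq\sigma\leq2$, uniformly in the $w_p$.
\end{proposition}
\begin{proof}
The sum over $A_4$-fields converges absolutely by Theorem \ref{th:torsion}(b). So does the sum over algebras with resolvent $\Q^3$, since $O(X^{1/2+\eps})$ of them have discriminant at most $X$. Two families remain.

\smallskip\noindent{\bf Algebras with reducible resolvent.}
The factors $\Q$ of the cubic resolvent correspond to the ways of writing $K=k[\sqrt\delta]$ with $k$ an \'etale quadratic algebra. As in \cite{CDO1}, we may therefore sum over $k$ and $\delta\in k^\times/k^{\times2}$, with a bounded weight depending only on $k$. We have $|\Delta(K)|=\Delta(k)^2N(\mathfrak d_{K/k})$.

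Expand $\prod_pw_p=\sum_q\prod_{p\mid q}(w_p-1)$, fix $k$ and $q$, and apply Poisson summation to $k^\times/k^{\times2}\subset\mathbb A_k^\times/\mathbb A_k^{\times2}$. The dual sum runs over the $O(|q\Delta(k)|^\eps)$ quadratic or trivial Hecke characters $\chi$ unramified outside $q$, $S$ and infinity. A prime $\mathfrak p$ away from $q$ and $S$ contributes the factor $1+\chi(\mathfrak p)N\mathfrak p^{-s}$. So each term is $L(s,\chi)/\zeta_k(2s)$ times a holomorphic function of size $O(q^{-2\sigma+\eps})$.

The conductor of $L(s,\chi)$ is $O(q^2|\Delta(k)|)$. For $\sigma\leq1$, convexity bounds $P(s)$ times the contribution of $(k,q)$ by
\[
(1+|s|)^{O(1)}|\Delta(k)|^{-2\sigma+(1-\sigma)/2+\eps}q^{1-3\sigma+\eps}.
\]
This is summable for $\sigma>2/3$, and for $\sigma\geq1$ the bound at $\sigma=1$ applies. The same argument with $k=\Q$ treats sums over quadratic algebras.

\smallskip\noindent{\bf Algebras $\Q\times F$ with $F$ a cubic field.}
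By the last remark, we may sum over all \'etale cubic algebras $F$. Here $\lambda_K(p)=1+\lambda_F(p)$, and we use \S2 with $d=3$. For unramified $F_p$, \eqref{eq:orders} gives $Z_p(\one)=1+(1+\lambda_F(p))T+O(|T|/p)$ and $Z_p(\Lambda)=\lambda_F(p)+O(1/p)$. For each local cubic algebra $\kappa$, let $1_\kappa$ be the characteristic function of the forms giving its maximal order. Then $w_p(\Q_p\times F_p;s)=Z_p(\phi_p,F_p;s)$ for
\[
\phi_p=(1+a_p+c_p-T)\one+(b_p+c_p-T)\Lambda+\sum_\kappa r_\kappa(s)1_\kappa,
\]
where $r_\kappa\ll p^{-1-2\sigma}$ for unramified $\kappa$, and $r_\kappa\ll p^{-2\sigma}$ otherwise.

The functions $1_\kappa$ are defined modulo $p^2$, so $\|\wh{1_\kappa}\|\ll p^4$ by Plancherel. Also $\|1_\kappa\|\leq1$, and $\|1_\kappa\|\leq1/p$ if $\kappa$ is ramified. Expand $\prod_p\phi_p$ and apply Proposition \ref{prop:convex}. For $\sigma\leq1$, the three kinds of terms other than $\one$ contribute $p^{1-3\sigma}$, $p^{3-6\sigma}$ and $p^{4-7\sigma}$. These exponents are less than $-1$ when $\sigma>5/7$, so the expansion converges by \eqref{eq:W}. Again the bound at $\sigma=1$ applies for $\sigma\geq1$. The individual terms have poles only at $1$ and $5/6$.
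\end{proof}

\section{Computing the double pole}

In this section we prove Theorem \ref{th:pole}. We use the coordinates of \cite{ST2} and, as there, slice along the short directions in the cusp.

\subsection{Setup}

Let $G_1=\SL_2\times\SL_3$. Let $\cB\geq0$ be a nonzero smooth $\SO_2\times\SO_3$-invariant function, compactly supported in the open orbit of $V(\R)$ with $i$ complex places. Using the invariant probability measure, put
\[
I(\lambda)=\int_{G_1(\Z)\backslash G_1(\R)}\sum_{x\in V(\Z)}\phi(x)\cB(\lambda^{-1}g^{-1}x)\,dg .
\]
Unfolding, with Bhargava's volume $\zeta(2)^2\zeta(3)/(2n_i)$ from \cite{B2}, gives for large $\sigma$
\begin{equation}\label{eq:unfold}
6\zeta(2)^2\zeta(3)\int_0^\infty I(\lambda)\lambda^{-12s}d^\times\lambda=n_i\,\xi_i(\phi;s)\int\cB(x)|\Delta(x)|^{s-1}dx .
\end{equation}

Take $g=ua$, where $u$ is lower unipotent with entries in $[-\frac12,\frac12]$ and
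\[
a=\bigl(\mathrm{diag}(t^{-1},t),\ \mathrm{diag}(s_1^{-2}s_2^{-1},s_1s_2^{-1},s_1s_2^2)\bigr).
\]
Let $\omega(u,a)$ be the characteristic function of the set where the rows of both matrices are Korkine--Zolotarev reduced. It vanishes unless $t,s_1,s_2\geq1/2$. It is independent of any one of $t,s_1,s_2$ once that variable exceeds $2$, and it equals $1$ when all three do. For the measure $t^{-2}s_1^{-6}s_2^{-6}du\,d^\times t\,d^\times s_1d^\times s_2$, this set has volume $\frac\pi6\cdot\frac{\zeta(3)}{36}$, by Siegel's mean value formula. So we may take
\begin{equation}\label{eq:dg}
dg=\frac{216}{\pi\zeta(3)}\,\omega(u,a)\,t^{-2}s_1^{-6}s_2^{-6}\,du\,d^\times t\,d^\times s_1d^\times s_2 .
\end{equation}

\subsection{Dividing the cusp into cones}

Let $w_j$ be the factor by which $\lambda a$ scales the coordinate $j$ of $V$. For a large constant $C$, put
\[
z=(z_0,z_1,z_2,z_3)=(\log C\lambda,\log2t,\log2s_1,\log2s_2),
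\]
so that $z_1,z_2,z_3\geq0$. Up to an additive constant, $\log w_j$ is the linear form $\ell_j(z)$ given by $\ell_{b_{ij}}=\ell_{a_{ij}}+2z_1$ and
\begin{align*}
\ell_{a_{11}}&=z_0-z_1-4z_2-2z_3,&\ell_{a_{12}}&=z_0-z_1-z_2-2z_3,&\ell_{a_{13}}&=z_0-z_1-z_2+z_3,\\
\ell_{a_{22}}&=z_0-z_1+2z_2-2z_3,&\ell_{a_{23}}&=z_0-z_1+2z_2+z_3,&\ell_{a_{33}}&=z_0-z_1+2z_2+4z_3.
\end{align*}
Write $j\preceq j'$ if $\ell_{j'}-\ell_j$ has nonnegative coefficients. The action of $u$ is unitriangular for this order, and the set $U=\{j:\ell_j(z)<0\}$ is closed downwards. If $C$ is large, induction along the order shows that $x_j=0$ for all $j\in U$ and all $x$ contributing to $I(\lambda)$.

If $U$ contains $b_{12}$, or $a_{23}$, or both $a_{13}$ and $b_{11}$, then this forces $\Delta(x)=0$, and there is no contribution. Nine sets $U$ remain. Put
\[
E(z)=12z_0-2z_1-6z_2-6z_3-\sum_{j\in U}\ell_j(z).
\]
Each of the nine regions is a cone over a polytope in the hyperplane $z_0=1$. Solving the linear inequalities gives the following vertices and simplices. One region is a pyramid, which we cut in two.
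\[
\begin{array}{c|c|c}
&(z_1,z_2,z_3)&E\\\hline
v_0&(0,0,0)&12\\
v_1&(1,0,0)&10\\
v_2&(0,1/4,0)&21/2\\
v_3&(0,0,1/2)&9\\
v_4&(3/5,2/5,0)&48/5\\
v_5&(1,1/3,1/3)&9\\
v_6&(0,1,0)&12\\
v_7&(1,2/3,2/3)&10\\
v_8&(3,0,2)&12\\
v_9&(3,1,0)&12
\end{array}
\qquad\qquad
\begin{array}{l|l}
U&\text{simplices}\\\hline
\emptyset&v_0v_1v_2v_3\\
a_{11}&v_1v_2v_3v_4\\
a_{11},b_{11}&v_2v_3v_4v_6\\
a_{11},a_{12}&v_1v_3v_4v_5\\
a_{11},a_{12},b_{11}&v_3v_4v_5v_7,\ v_3v_4v_6v_7\\
a_{11},a_{12},a_{22}&v_1v_3v_5v_8\\
a_{11},a_{12},a_{22},b_{11}&v_3v_5v_7v_8\\
a_{11},a_{12},a_{13}&v_1v_4v_5v_9\\
a_{11},a_{12},a_{13},a_{22}&v_1v_5v_8v_9
\end{array}
\]

On one of these ten cones, write $z=\sum_vy_v\cdot(1,v)$ with $y_v\geq0$. Call a bounded measurable function \emph{elementary} if it depends only on some subset of the $y_v$, and decays faster than any exponential in those variables. Products of elementary functions are elementary.

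\begin{lemma}\label{lem:cone}
On each cone, the integrand defining $I(\lambda)$, integrated over $u$, is $e^{E(z)}$ times a finite sum of elementary functions.
\end{lemma}
\begin{proof}
On the cone, $z_1,z_2,z_3$ and the $\ell_j$ with $j\notin U$ are nonnegative combinations of the $y_v$. In particular, $\omega$ is a finite sum of elementary functions, uniformly in $u$.

Let $\phi_U$ and $\cB_U$ be the restrictions of $\phi$ and $\cB$ to the subspace where the coordinates in $U$ vanish. By Poisson summation, the sum over $x$ equals
\[
\prod_{j\notin U}w_j\sum_{x^*}\wh{\phi_U}(x^*)\,\wh{\cB_U}(w\cdot{}^tu\,x^*),
\]
where $x^*$ runs over a fixed lattice. The product of $\prod_{j\notin U}w_j$ with $t^{-2}s_1^{-6}s_2^{-6}$ is a constant multiple of $e^{E(z)}$.

Group the $x^*$ according to the set $J$ of those $j\notin U$ with $j\preceq j'$ for some $j'$ in the support of $x^*$. The vector ${}^tu\,x^*$ is supported on $J$, and it agrees with $x^*$ at the maximal elements of $J$, where $x^*$ is nonzero. We have $w_j\gg1$ for $j\notin U$, and $w_j\ll w_{j'}$ for $j\preceq j'$. So the group depends only on $u$ and the $w_j$ with $j\in J$, and it decays faster than any power of each such $w_j$. It is therefore elementary, uniformly in $u$.
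\end{proof}

An elementary function contributes to the left side of \eqref{eq:unfold} an entire function times $\prod_v(12s-E(v))^{-1}$, where $v$ runs over the vertices whose variables it does not involve. Only $v_3$ and $v_5$ have $E=9$. So the double pole at $3/4$ comes from the four cones containing the edge $v_3v_5$, and from the terms that survive as $y_{v_3},y_{v_5}\to\infty$.

\subsection{The contribution of the edge}

Put $r=w_{a_{22}}$ and $r'=w_{b_{11}}$. These are constant in the directions $v_3$ and $v_5$, and the four cones project onto the four quadrants of the $(\ell_{a_{22}},\ell_{b_{11}})$-plane. As $y_{v_3},y_{v_5}\to\infty$, we have $\omega=1$, and every $w_j$ with $j\notin\{a_{11},a_{12},a_{22},b_{11}\}$ tends to infinity. So only the groups with $J\subset\{a_{22},b_{11}\}$ survive.

Let $\nu(a,b)$ be the mean of $\phi$, and $\cB_0(a,b)$ the integral of $\cB$, over the set where $(a_{11},a_{12},a_{22},b_{11})=(0,0,a,b)$. We have
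\[
\frac{\lambda^{12}t^{-2}s_1^{-6}s_2^{-6}}{w_{a_{11}}w_{a_{12}}}=\lambda^9(rr')^{1/2}.
\]
Undoing the Poisson summation, we see that on all four cones the surviving integrand is the constant in \eqref{eq:dg} times
\[
\lambda^9(rr')^{-1/2}\sum_{a,b\in\Z}\nu(a,b)\cB_0(a/r,b/r').
\]
Moreover $dz=\frac1{12}\,dy_{v_3}dy_{v_5}d^\times r\,d^\times r'$. Hence the coefficient of $(12s-9)^{-2}$ in $\int I(\lambda)\lambda^{-12s}d^\times\lambda$ is $\frac{18}{\pi\zeta(3)}\mathcal J(\frac12,\frac12)$, where
\[
\mathcal J(w,w')=\sum_{\text{quadrants}}\iint r^{-w}r'^{-w'}\sum_{a,b}\nu(a,b)\cB_0(a/r,b/r')\,d^\times r\,d^\times r'.
\]
Here the integral over each quadrant is continued meromorphically. Its only poles are at $w\in\{0,1\}$ and $w'\in\{0,1\}$.

The terms with $ab=0$ cancel, because the continued integrals of $r^{-w}$ over $(0,r_0)$ and $(r_0,\infty)$ add to zero. Let $V'$ be the slice $a_{11}=a_{12}=0$. The density $\nu(a,b)$ is a product of local factors, each depending only on $|a|_p$ and $|b|_p$. So the remaining terms give
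\[
\mathcal J(w,w')=\sum_{a,b\geq1}\frac{\nu(a,b)}{a^wb^{w'}}\int_{V'(\R)}\cB\,|a_{22}|^{w-1}|b_{11}|^{w'-1}.
\]
Comparing Euler factors with those of $\zeta(w)\zeta(w')$, we obtain
\begin{equation}\label{eq:J}
\mathcal J(\tfrac12,\tfrac12)=\zeta(1/2)^2\prod_pM_p(\phi_p)\int_{V'(\R)}\cB\,|a_{22}b_{11}|^{-1/2}.
\end{equation}

\subsection{The local integrals}

For $x\in V(\Q_v)$, let $\mathcal I_v(x)$ be the mean of $|\ind_x(\xi)|_v^{-1/2}$ over the unit sphere if $v=\infty$, and over the primitive vectors if $v=p$. By \eqref{eq:index}, we have $\ind_x(e_1)=\pm a_{22}a_{13}^2b_{11}^3$ on $V'$.

Let $\varphi$ be invariant under $\SO_2\times\SO_3$ or under $G(\Z_p)$. In the integral of $\varphi\,\mathcal I_v$ we may take $\xi=e_1$. Rotate $(a_{11},b_{11})$ to make $a_{11}=0$, and then rotate $(a_{12},a_{13})$ to make $a_{12}=0$. The Jacobians are $c_v|b_{11}|_v$ and $c_v|a_{13}|_v$, where $c_\infty=\pi$ and $c_p=1+1/p$. Thus
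\begin{equation}\label{eq:slice}
\int_{V(\Q_v)}\varphi\,\mathcal I_v=c_v^2\int_{V'(\Q_v)}\varphi\,|a_{22}b_{11}|_v^{-1/2}.
\end{equation}

Since $\ind_x$ is a sextic, $|\ind_x|_v^{-1/2}$ is a density on $\PP^2(\Q_v)$. Also $\ind_x(\xi)^2=\disc(\xi)/\Delta(x)$. It follows that $|\Delta(x)|_v^{1/4}\mathcal I_v(x)$ is $G(\Q_v)$-invariant. For $v=p$, we have $\#G(\F_p)=p^{12}(1-p^{-1})(1-p^{-2})^2(1-p^{-3})$. So \eqref{eq:mass} and \eqref{eq:slice} give
\begin{equation}\label{eq:Mp}
M_p(\phi_p)=(1-p^{-1/2})^2(1-p^{-1})\sum_K\frac{|\Delta(K)|_p}{\#\Aut(K)}Z_p(\phi_p,K;\tfrac34)\int_{(\cO_K/\Z_p)_{\rm prim}}|\ind_K(\xi)|_p^{-1/2}d\xi .
\end{equation}

For $v=\infty$, we get $\mathcal I_\infty(x)=\frac3{4\pi}\mathcal V_i|\Delta(x)|^{-1/4}$. Here $\mathcal V_i$ is the volume of $\{|\disc\xi|\leq1\}$ in $(\R^{4-2i}\times\C^i)/\R$, with twice Lebesgue measure on $\C$. For a ternary sextic $h$, the set $|h|\leq1$ has volume $\frac23\iint|h(x,y,1)|^{-1/2}dx\,dy$. Therefore
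\begin{align*}
\mathcal V_0&=\tfrac23\iint_{\R^2}|xy(1+x)(1+y)(x-y)|^{-1/2}dx\,dy,\\
\mathcal V_1&=\tfrac{2\sqrt2}3\iint_{\R^2}|(x-y)(1+x^2)(1+y^2)|^{-1/2}dx\,dy,\\
\mathcal V_2&=\tfrac43\iint_{\R^2}|(x^2-y^2)(1+x^2)(1+y^2)|^{-1/2}dx\,dy .
\end{align*}
The substitution $x=\sinh(a+b)$, $y=\sinh(a-b)$ separates the last two integrals. It gives $\mathcal V_1=\frac43B(\frac14,\frac12)B(\frac14,\frac14)$ and $\mathcal V_2=\frac23B(\frac14,\frac14)^2$. The first integral is a sum over twelve chambers, permuted transitively by $S_4$. The substitution $(x,y)\mapsto(x^2,y^2)$ turns the third integral into the sum over two of them. So $\mathcal V_0=3\mathcal V_2$, and in all cases
\[
\mathcal V_i=\frac{2\Gamma(1/4)^4}{3\pi}\,\kappa_i .
\]

\noindent{\bf Proof of Theorem \ref{th:pole}:}
By \eqref{eq:unfold}, \eqref{eq:J} and \eqref{eq:slice}, the limit equals
\[
\frac{6\zeta(2)^2\zeta(3)}{n_i}\cdot\frac1{144}\cdot\frac{18}{\pi\zeta(3)}\cdot\frac{3\mathcal V_i}{4\pi^3}\,\zeta(1/2)^2\prod_pM_p(\phi_p)=\frac{\mathcal V_i}{64n_i}\,\zeta(1/2)^2\prod_pM_p(\phi_p).
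\]
Inserting the value of $\mathcal V_i$ gives the theorem.\qed

\section{Putting the pieces together}

Let $\cP$ be a finite set of primes outside $S$. For $p\in S\cup\cP$, let $\phi_p$ be the characteristic function of the points giving maximal orders of algebras in $\Sigma_p$. Let $\phi_p=\one$ at the other primes, and put $\phi^\cP=\prod_p\phi_p$. Let $\Phi^\cP(s)$ be the part of \eqref{eq:xi}, for $\phi^\cP$, that comes from $S_4$-fields. Let $N^\cP(\psi,X)$ be the corresponding smoothed count.

\begin{proposition}\label{prop:sieve}
Let $\psi_1$ be the smooth compactly supported function with $\wt\psi_1(s)=s^2P(s)\wt\psi(s)$, obtained by applying a polynomial in $x\frac d{dx}$ to $\psi$. Then $N^\cP(\psi_1,X)\ll X^{\theta+\eps}$, uniformly in $\cP$.
\end{proposition}
\begin{proof}
In $\phi^\cP$, replace $\phi_p$ by $\Psi_p(p^{-w_1},\dots,p^{-w_4})$ for each $p\in\cP$. Expand the result as a finite sum $\sum_{\mathbf q}\phi_{\mathbf q}\,q_1^{-w_1}\cdots q_4^{-w_4}$. Take a smooth partition of unity $1=\sum_NU(q/N)$ on $q\geq1$, with $N$ running over powers of two and $U$ supported in $[1/2,2]$. For a block $\mathbf N=(N_1,\dots,N_4)$, put
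\[
D_{\mathbf N}(K;s)=\sum_{\mathbf q}\prod_{j=1}^4U(q_j/N_j)q_j^{-2s}\prod_pZ_p(\phi_{\mathbf q,p},K_p;s).
\]
By Lemma \ref{lem:identity},
\begin{equation}\label{eq:blocks}
N^\cP(\psi_1,X)=\sum_{\mathbf N}\sum_K\frac1{2\pi i}\int_{(2)}D_{\mathbf N}(K;s)\Bigl(\frac X{|\Delta(K)|}\Bigr)^s\wt\psi_1(s)\,ds,
\end{equation}
where $K$ runs over $S_4$-fields of the given signature. The integral vanishes unless $|\Delta(K)|(N_1N_2N_3N_4)^2\ll X$. So there are $O(X^\eps)$ blocks to consider.

\smallskip\noindent{\bf Blocks with $N_1N_2^4N_3^3N_4^4\leq X^\theta$.}
We first extend the sum to all \'etale algebras $K$ of this signature, with weights $1/\#\Aut(K)$. By Mellin inversion of $U$, the function $D_{\mathbf N}$ is an average of Euler products, against a measure of bounded mass. Their factors at $p\in\cP$ are $Z_p(\Psi_p(\mathbf x),K_p;s)$, with $x_j=p^{-2s-i\tau_j}$ and $\tau_j$ real. By Lemma \ref{lem:local}, these factors and the factors $Z_p(\one,K_p;s)$ satisfy the hypotheses of Proposition \ref{prop:nonS4} uniformly. So the added algebras contribute $O(X^{5/7+\eps})$.

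The extended sum is a combination of the functions $\xi_i(\phi_{\mathbf q};s)$. Shift to $\sigma=\eps$; the factor $P(s)$ cancels all the poles. The variable $q_1$ enters only through a scalar $e(q_1)$, formed from the coefficients of the polynomials $e_p$. The absolute values of the terms of $e_p(1/p)$ sum to $1+O(1/p)$, so $\sum_{q_1\leq2N_1}|e(q_1)|\ll N_1^{1+\eps}$. By Proposition \ref{prop:convex}, Lemma \ref{lem:local}(c) and \eqref{eq:W}, the block contributes
\[
\ll X^\eps N_1\sum_{q_2,q_3,q_4}q_2^3q_3^2\operatorname{rad}(q_4)^7\,W(q_2q_3\operatorname{rad}q_4)\ll X^\eps N_1N_2^4N_3^3N_4^4\leq X^{\theta+\eps}.
\]
Here we used $\operatorname{rad}(q_4)^2\leq q_4$.

\smallskip\noindent{\bf Blocks with $N_1N_2^4N_3^3N_4^4>X^\theta$.}
Shift each nonzero integral in \eqref{eq:blocks} to $\sigma=\theta$. For $p\in\cP$, define a power series $H_p$ by
\[
Z_p(\Psi_p(\mathbf x),K_p;s)=(1-\lambda_F(p)x_2)(1-\lambda_K(p)x_3)H_p(\mathbf x).
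\]
Its constant term is $1+O(p^{-2\theta})$. By Lemma \ref{lem:local}, the absolute values of its terms at $\mathbf x=(p^{-1},p^{-1/2},p^{-1/2},p^{-1/2})$ sum to $1+O(1/p)$ if $p\nmid\Delta(K)$, and to $O(1)$ otherwise.

Accordingly write $\mathbf q=(h_1,h_2a,h_3b,h_4)$. The variables $a\leq2N_2$ and $b\leq2N_3$ are composed of primes in $\cP$, and carry the coefficients $\mu(a)\lambda_F(a)$ and $\mu(b)\lambda_K(b)$. The coefficients $H(\mathbf h)$ of the other variables satisfy
\[
\sum_{h_j\leq2N_j}|H(\mathbf h)|\,h_1^{-1}(h_2h_3h_4)^{-1/2}\ll X^\eps .
\]
Separate $a$ from $h_2$, and $b$ from $h_3$, using
\[
U(q/N)q^{-2s}=\frac1{2\pi i}\int_{(1/2)}\wt U(w-2s)N^{w-2s}q^{-w}dw .
\]
This bounds $|D_{\mathbf N}(K;s)|$ by $X^\eps N_1^{1-2\theta}(N_2N_3N_4)^{1/2-2\theta}$ times an average of $|D(\rho_F)D'(\rho_K)|$. Here $D$ and $D'$ are polynomials of lengths $N_2$ and $N_3$, and the averaging measure has bounded mass and is independent of $K$.

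Consider the fields with $|\Delta(K)|\asymp Y$, and put $X'=Y(N_2N_3N_4)^2\ll X/N_1^2$. Then $N_2^4N_3^3N_4^4>X^\theta/N_1\gg X'^\theta$, so Theorem \ref{th:bilinear} applies. These fields contribute
\[
\ll X^\eps(X/X')^\theta N_1^{1-2\theta}X'^\theta\leq X^{\theta+\eps}.
\]
Summing over dyadic $Y$ completes the proof.
\end{proof}

\noindent{\bf Proof of Theorems \ref{th:main} and \ref{th:dirichlet}:}
For $\sigma>1$ we have
\[
s^2P(s)\wt\psi(s)\Phi^\cP(s)=\int_0^\infty N^\cP(\psi_1,X)X^{-s}d^\times X,
\]
and the integrand vanishes for small $X$. Let $\cP$ increase to the set of all primes outside $S$. For each $X$, the count $N^\cP(\psi_1,X)$ is eventually equal to $N_\Sigma(\psi_1,X)$. By Proposition \ref{prop:sieve} and dominated convergence, the left side converges uniformly on $\theta+\eps\leq\sigma\leq2$. The limit is a bounded holomorphic continuation of $s^2P(s)\wt\psi(s)\Phi_\Sigma(s)$. We can choose $\psi$ with $\wt\psi$ nonzero at any given point, so $P(s)\Phi_\Sigma(s)$ is holomorphic for $\sigma>\theta$.

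By Proposition \ref{prop:nonS4}, $\xi_i(\phi^\cP;s)-\Phi^\cP(s)$ is regular at $3/4$. So Theorem \ref{th:pole} gives the coefficient of $(s-3/4)^{-2}$ in $\Phi^\cP$. For $p\in S\cup\cP$, formula \eqref{eq:Mp} shows that $M_p(\phi_p)$ is the factor at $p$ in $C_{3/4}(\Sigma)$, and that it is positive. We have $M_p(\one)=1$ and $Z_p(\one,K;3/4)=1+O(p^{-3/2})$. So \eqref{eq:Mp} also shows that this factor is $1+O(p^{-3/2})$ for $p\notin S$. The product therefore converges to a positive number, and $C_{3/4}(\Sigma)>0$ because $\zeta(1/2)\neq0$. Passing to the limit in $\cP$, we find
\[
\Phi_\Sigma(s)=\frac{C_{3/4}(\Sigma)}{(s-3/4)^2}+\frac{C'_{3/4}(\Sigma)}{s-3/4}+O(1)
\]
near $3/4$, for some constant $C'_{3/4}(\Sigma)$.

Finally, shift the contour in
\[
N_\Sigma(\psi,X)=\frac1{2\pi i}\int_{(2)}\Phi_\Sigma(s)\wt\psi(s)X^sds
\]
to $\sigma=\theta+\eps$. The new integral is $O(X^{\theta+\eps})$, and the pole at $3/4$ gives the two new terms of Theorem \ref{th:main}. Comparison with \eqref{eq:ST} shows that the poles at $1$ and $5/6$ are at most simple, with residues $C_1(\Sigma)$ and $C_{5/6}(\Sigma)$.\qed

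\end{document}
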